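\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Ind}{\mathbb{I}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Embedded eigenvalues of non-local Schr\"odinger operators]{Non-local Schr\"odinger operators with compactly supported potentials: an embedded eigenvalue analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
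By a theorem of Kato, a Schr\"odinger operator with a short range potential has no positive eigenvalue. We show that this fails for the fractional and the relativistic Schr\"odinger operators, in every dimension and for every order, even when the potential is smooth and compactly supported. In fact, a set of positive energies is contained in the point spectrum for some such potential if and only if it is finite. In the opposite direction, we prove that square wells and obstacles without cavities have no positive eigenvalue. The proofs rely on a relation, resembling one used in \cite{DPS} for first passage times, that transfers invariant functions between a diffusion and a non-local generator by means of a Markov kernel.
\end{abstract}
\maketitle

\section{Introduction}

One of the basic facts of scattering theory is Kato's theorem \cite{Kato}: if $V$ is bounded and $V(x)=o(|x|^{-1})$ at infinity, then $-\Delta+V$ has no positive eigenvalue. The rate is sharp, by the example of von Neumann and Wigner \cite{vNW}, and $L^p$ versions are given in \cite{IJ,KT}. For a compactly supported potential the proof has two steps. Rellich's lemma \cite{Rellich} shows that an eigenfunction vanishes outside a ball, and unique continuation shows that it vanishes everywhere.

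In relativistic quantum mechanics and in models of anomalous transport, the Laplacian is replaced by a non-local operator such as $\sqrt{-\Delta+m^2}-m$ or $(-\Delta)^s$, $0<s<1$. To the best of our knowledge, it has remained open whether Kato's theorem holds for these operators, even for smooth compactly supported potentials. Their scattering theory has been developed outside a possible discrete set of embedded eigenvalues \cite{BN,ZHZ}, and dispersive estimates are proved under the assumption that this set is empty \cite{EGG}. It is known to be empty under smallness, virial or Mourre conditions \cite{RU,ILS}. Positive eigenvalues were constructed by L\H{o}rinczi and Sasaki \cite{LS} and by Cuenin \cite{Cuenin}, but with potentials that decay only like $|x|^{-1}$, as in the classical counterexamples. Compactly supported examples are known for differential operators of higher order \cite{FSWY}, for which unique continuation can fail. The fractional Laplacian, on the contrary, has very strong unique continuation properties.

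Here we answer the question in the negative. Let $\psi$ be an unbounded complete Bernstein function which is not affine. We show in Theorem \ref{thm:one} that every positive number is an eigenvalue of $\psi(-\Delta)+V$ for some $V\in C_c^\infty(\R^d)$ with $V\leq 0$. Thus, within this family of kinetic energies, Kato's theorem characterizes the Laplacian. For the fractional and relativistic operators we go further. By Theorem \ref{thm:many}, one potential can produce any prescribed finite set of positive eigenvalues, and by Theorem \ref{thm:finite} it cannot produce infinitely many. Finally, Theorem \ref{thm:step} shows that the conclusion of Kato's theorem does hold for step potentials of any height and sign, provided that their support encloses no cavity. This condition cannot be removed.

Our approach has a parallel in the work of D'Onofrio, Patie and Sacerdote \cite{DPS} on Jacobi processes with jumps. Using an intertwining relation from \cite{CPSV}, they obtain the invariant functions of a non-local generator from those of a classical diffusion through a Markov kernel built from a Bernstein function. We make a similar transfer between a subordinate Brownian motion and the Brownian motion. There are two differences. Our kernel depends on the energy, so it links the two generators at one spectral value at a time. In exchange, it links their invariant functions on every open set, and hence on the complement of the support of $V$. The kernel is given by a divided difference of $\psi$. This function was used by Kwa\'snicki \cite{Kw} for the spectral problem in a half-line; see \cite{DFGP,KW} for recent comparisons between the non-local and the classical Dirichlet problems. As in \cite{vNW}, our first example is obtained by choosing the eigenfunction and solving for the potential. Two further antecedents, from the theory of water waves, are described in Remark \ref{rem:water}.

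Section 2 introduces the operators. Section 3 contains the transfer relation, the construction of embedded eigenvalues and the bound on their number. Section 4 deals with step potentials and gives an explicit example. The facts about the classical radial Laplacian that we need are collected in the Appendix.

\section{A subordinate Brownian motion as a kinetic energy}

We denote by $\mathbf{B}$ the set of functions
\begin{equation}\label{eq:psi}
\psi(z)=bz+\int_{(0,\infty)}\frac{z}{z+t}\,\Pi(dt),\qquad z\geq 0,
\end{equation}
where $b\geq0$, $\Pi$ is a non-zero positive measure with $\int(1+t)^{-1}\Pi(dt)<\infty$, and $\psi(z)\to\infty$ as $z\to\infty$. These are the unbounded, non-affine complete Bernstein functions that vanish at $0$, see \cite{SSV}. Each of them is a concave increasing bijection of $[0,\infty)$. We write $\mathbf{B}_*$ for the set of $\psi\in\mathbf{B}$ that have no meromorphic extension to the whole complex plane. For $0<s<1$ and $m>0$, the functions
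\begin{equation}\label{eq:examples}
z^s,\qquad (z+m^2)^s-m^{2s},\qquad z+z^s
\end{equation}
belong to $\mathbf{B}_*$, and so does $\log(1+z)$.

Let $d\geq1$, and let $H_0=\psi(-\Delta)$ be the Fourier multiplier on $L^2(\R^d)$ with symbol $\psi(|\xi|^2)$. If $B$ is the Brownian motion with generator $\Delta$, then $-H_0$ generates the process obtained by running $B$ with an independent subordinator of Laplace exponent $\psi$. For a bounded real function $V$ with compact support, we set
\[
H_V=H_0+V.
\]
This operator is self-adjoint on the domain of $H_0$. Since $V(H_0+1)^{-1}$ is compact, its essential spectrum is $[0,\infty)$, so every positive eigenvalue is embedded. The operator commutes with complex conjugation, and we work with real functions throughout.

We say that $u\in L^2(\R^d)$ is $\lambda$-invariant for $H_0$ on an open set if the tempered distribution $(H_0-\lambda)u$ vanishes there. An eigenfunction of $H_V$ has this property outside the support of $V$. To each energy $\lambda>0$ we attach the numbers
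\begin{equation}\label{eq:par}
q=\psi^{-1}(\lambda),\qquad \mu=\sqrt q,\qquad c=1/\psi'(q).
\end{equation}
When several energies $\lambda_j$ are involved, these numbers carry the same index.

\begin{remark}\label{rem:water}
For $\psi(z)=\sqrt z$, the operator $H_0$ is the Dirichlet-to-Neumann map of a half-space, and $H_0u=\lambda u$ is the linearized free surface condition for waves in deep water. In that setting, John \cite{John} proved a uniqueness theorem by averaging the velocity potential along vertical lines, which produces a solution of the Helmholtz equation. McIver \cite{McIver} found trapped modes for a pair of floating bodies by placing two sources whose waves cancel at infinity. Theorems \ref{thm:step} and \ref{thm:one} can be seen as counterparts of these two results for Schr\"odinger operators.
\end{remark}

\section{Non-local Schr\"odinger operators and their embedded eigenvalues}

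We first relate the invariant functions of $H_0$ to those of the Laplacian. We then construct one embedded eigenvalue, next several, and finally we bound their number.

\subsection{Transfer of invariant functions}
For $\lambda>0$, let
\begin{equation}\label{eq:w}
w_\lambda(z)=\frac{\psi(z)-\lambda}{z-q}=b+\int_{(0,\infty)}\frac{t\,\Pi(dt)}{(z+t)(q+t)},\qquad \Lambda_\lambda=w_\lambda(-\Delta).
\end{equation}
The second expression follows from the identity
\begin{equation}\label{eq:id}
\frac{z}{z+t}-\frac{q}{q+t}=\frac{t(z-q)}{(z+t)(q+t)}.
\end{equation}
Thus $w_\lambda$ is positive and completely monotone, with $w_\lambda(0)=\lambda/q$. It follows that $\frac q\lambda\Lambda_\lambda$ is a Markov operator. It maps $f$ to $x\mapsto\E[f(x+B_R)]$, where $R$ is an independent time with Laplace transform $\frac q\lambda w_\lambda$. The next lemma describes its inverse.

\begin{lemma}\label{lem:S}
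Let $\psi\in\mathbf B$ and $\lambda>0$. There is a non-zero positive measure $\rho$ on $(0,\infty)$, with $\int t^{-1}\rho(dt)<\infty$, such that
\begin{equation}\label{eq:S}
\frac1{w_\lambda(z)}=c+(z-q)S_\lambda(z),\qquad\text{where}\quad S_\lambda(z)=\int\frac{\rho(dt)}{z+t}.
\end{equation}
The operator $S_\lambda(-\Delta)$ is the convolution with a function $\Sigma_\lambda\in L^1(\R^d)$ which is strictly positive and radially decreasing.
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $w_\lambda$ is a non-zero Stieltjes function. Its reciprocal is therefore a complete Bernstein function \cite[Theorem 7.3]{SSV}, that is,
\[
\frac1{w_\lambda(z)}=\frac q\lambda+b'z+\int_{(0,\infty)}\frac{z}{z+t}\,\Pi'(dt)
\]
with $b'\geq0$ and $\int(1+t)^{-1}\Pi'(dt)<\infty$. Since $\psi$ is unbounded, $b'=\lim_{z\to\infty}1/(zw_\lambda(z))=0$. Since $w_\lambda$ is not constant, $\Pi'\neq0$. Now $1/w_\lambda(q)=c$, and \eqref{eq:id} gives \eqref{eq:S} with $\rho(dt)=t(q+t)^{-1}\Pi'(dt)$. The last claim holds because the kernel of $(-\Delta+t)^{-1}$ is positive and radially decreasing, with integral $1/t$.
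\end{proof}

\begin{proposition}\label{prop:transfer}
Let $\psi\in\mathbf B$ and $\lambda>0$. For every $u\in L^2(\R^d)$ we have, in the sense of tempered distributions,
\begin{equation}\label{eq:transfer}
(H_0-\lambda)u=(-\Delta-q)\Lambda_\lambda u.
\end{equation}
In particular, $u$ is $\lambda$-invariant for $H_0$ on an open set if and only if $\Lambda_\lambda u$ is $q$-invariant for $-\Delta$ on that set. Moreover, the following hold.
\begin{enumerate}
\item If $v\in H^2(\R^d)$ and $g=(-\Delta-q)v$, then $u=cv+\Sigma_\lambda*g$ is in the domain of $H_0$, and $(H_0-\lambda)u=g$.
\item If $u$ is $\lambda$-invariant for $H_0$ outside a compact set $F$, then $\Lambda_\lambda u$ vanishes on every unbounded component of $\R^d\setminus F$.
\end{enumerate}
\end{proposition}

\begin{proof}
The relation \eqref{eq:transfer} is \eqref{eq:w} on the Fourier side. In (1), $u\in L^2$, and \eqref{eq:S} shows that $\Lambda_\lambda u=v$. Hence $(H_0-\lambda)u=g\in L^2$. In (2), $\Lambda_\lambda u$ is a square integrable solution of the Helmholtz equation outside $F$. It vanishes outside a large ball by Rellich's lemma \cite{Rellich}, and it is real analytic on $\R^d\setminus F$.
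\end{proof}

\subsection{A single embedded eigenvalue}
Our first result turns the ground state of a killed Brownian motion into a bound state in the continuous spectrum of $H_V$.

\begin{theorem}\label{thm:one}
Let $\psi\in\mathbf B$. Let $\Omega\subset\R^d$ be a bounded smooth domain, let $q$ be the first eigenvalue of its Dirichlet Laplacian, and let $U$ be an open neighbourhood of $\partial\Omega$. Then there is $V\in C_c^\infty(U)$, $V\leq0$, such that $\psi(q)$ is an eigenvalue of $H_V$. In particular, every $\lambda>0$ is an eigenvalue of $H_V$ for some non-positive $V\in C_c^\infty(\R^d)$.
\end{theorem}

\begin{proof}
Put $\lambda=\psi(q)$, and let $\varphi$ be the positive Dirichlet ground state, extended by zero outside $\Omega$. By Green's formula,
\[
(-\Delta-q)\varphi=-\gamma,
\]
where $\gamma$ is the measure on $\partial\Omega$ whose density is the inner normal derivative of $\varphi$. This measure is positive, with mass $|\gamma|=q\int\varphi>0$.

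For $0<\epsilon<1$, let $v_\epsilon$ and $\gamma_\epsilon$ be the convolutions of $\varphi$ and $\gamma$ with a smooth probability density supported in the ball of radius $\epsilon$. By Proposition \ref{prop:transfer}(1), the smooth function
\begin{equation}\label{eq:u}
u=cv_\epsilon-\Sigma_\lambda*\gamma_\epsilon
\end{equation}
is in the domain of $H_0$, and $(H_0-\lambda)u=-\gamma_\epsilon$.

Let $F_\epsilon$ be the set of points at distance at most $\epsilon$ from $\partial\Omega$. It contains the support of $\gamma_\epsilon$. On $F_\epsilon$ we have
\[
v_\epsilon\leq\sup_{F_{2\epsilon}}\varphi\qquad\text{and}\qquad
\Sigma_\lambda*\gamma_\epsilon\geq|\gamma|\inf\{\Sigma_\lambda(x):|x|\leq\operatorname{diam}\Omega+2\}.
\]
The first bound tends to $0$ with $\epsilon$, while the second is positive and independent of $\epsilon$. We can thus fix $\epsilon$ such that $F_\epsilon\subset U$ and $u<0$ on $F_\epsilon$. Define $V=\gamma_\epsilon/u$ on the open set $\{u<0\}$, and $V=0$ elsewhere. Then $V\in C_c^\infty(U)$, $V\leq 0$ and $H_Vu=\lambda u$. The last assertion follows by dilating $\Omega$.
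\end{proof}

\begin{remark}
Far from $\Omega$, the eigenfunction \eqref{eq:u} equals $-\Sigma_\lambda*\gamma_\epsilon$, which is strictly negative. So it is the first step of the classical proof that breaks down. Rellich's lemma applies to $\Lambda_\lambda u$ but not to $u$, and unique continuation has no open set of zeros to start from.
\end{remark}

\subsection{Prescribed embedded eigenvalues}
Dividing by the eigenfunction handles only one energy. The following result needs a different argument.

\begin{theorem}\label{thm:many}
Let $\psi\in\mathbf B_*$ and let $\lambda_1,\dots,\lambda_N$ be distinct positive numbers. Let $\ell_1,\dots,\ell_N$ be non-negative integers, equal to $0$ or $1$ if $d=1$. There is a radial $V\in C_c^\infty(\R^d)$, $V\leq0$, such that every $\lambda_j$ is an eigenvalue of $H_V$. More precisely, for each $j$ there is a function $f_j$ such that $f_j(|x|)Y(x/|x|)$ is an eigenfunction with eigenvalue $\lambda_j$ for every non-zero spherical harmonic $Y$ of degree $\ell_j$.
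\end{theorem}

In particular, when $d\geq3$ all the multiplicities can be made as large as we wish.

\subsection{Proof of Theorem \ref{thm:many}}
For each $j$ we construct a potential on the line which totally reflects the waves of energy $\lambda_j$, and not those of the other prescribed energies. We then place these potentials on distant concentric spheres, and adjust their depths and radii.

Until Lemma \ref{lem:glue} we work on the line, where
\[
\Sigma_\lambda(x)=\int\frac{e^{-\sqrt t|x|}}{2\sqrt t}\,\rho(dt).
\]
Let $\K_\lambda$ be the convolution with the locally integrable function
\[
k_\lambda(x)=\Sigma_\lambda(x)+\frac c\mu\sin(\mu x)\,\Ind_{\{x<0\}},
\]
and let $\K_\lambda^*$ be the convolution with $k_\lambda(-x)$. Then
\begin{equation}\label{eq:KK}
(\K_\lambda-\K_\lambda^*)g(x)=\frac c\mu\int\sin\big(\mu(x-x')\big)g(x')\,dx'.
\end{equation}
For every compact interval $J$, the operators $\K_\lambda$ and $\K_\lambda^*$ are compact on $L^2(J)$ and adjoint to each other.

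A \emph{well} is a bounded measurable function $W\leq0$ on $\R$ with compact support. Given a well $W$ and a compact interval $J$ containing its support, we set
\[
\Nc_\lambda(W)=\ker(I+W\K_\lambda),\qquad\widetilde\Nc_\lambda(W)=\ker(I+\K_\lambda^*W),
\]
the kernels being taken in $L^2(J)$. We extend $g\in\Nc_\lambda(W)$ to $\R$ by zero, and $\tilde u\in\widetilde\Nc_\lambda(W)$ by the formula $\tilde u=-\K_\lambda^*(W\tilde u)$. The two spaces then do not depend on $J$. By the Fredholm alternative they have the same finite dimension. We say that $W$ is a \emph{mirror at $\lambda$} if they are spanned by single functions $g$ and $\tilde u$ such that
\begin{equation}\label{eq:mirror}
\int g\tilde u\neq0\qquad\text{and}\qquad\int g(x)e^{i\mu x}\,dx\neq0.
\end{equation}
The first condition says that $1$ is an algebraically simple eigenvalue of $-W\K_\lambda$.

\begin{lemma}\label{lem:mirror}
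Let $\psi\in\mathbf B$ and $\lambda>0$. If $\epsilon>0$ is small enough, then every well which is negative on $(0,\epsilon)$ and zero outside $[0,\epsilon]$ has a positive multiple that is a mirror at $\lambda$.
\end{lemma}

\begin{proof}
Since $\Sigma_\lambda$ is positive and radially decreasing, we can choose $\epsilon<\pi/(2\mu)$ so that $k_\lambda>0$ on $[-\epsilon,\epsilon]$. Let $W$ be a well as in the statement. The compact operator $-W\K_\lambda$ on $L^2(0,\epsilon)$ has an almost everywhere positive kernel, and so has its adjoint. By Jentzsch's theorem \cite[Theorem V.6.6]{Schaefer}, their common spectral radius $r$ is positive and is a simple eigenvalue of each, with almost everywhere positive eigenfunctions $g$ and $\tilde u$. Then $\int g\tilde u>0$ and $\int g(x)\cos(\mu x)\,dx>0$. Hence $W/r$ is a mirror at $\lambda$.
\end{proof}

The assumption $\psi\in\mathbf B_*$ enters only through the next lemma.

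\begin{lemma}\label{lem:tail}
Let $\psi\in\mathbf B_*$, and let $g\in L^2(\R)$ be non-zero with compact support. Then $\Sigma_\lambda*g$ and its derivative tend to $0$ at $-\infty$, and $\Sigma_\lambda*g$ has no zero on some half-line $(-\infty,x_0)$.
\end{lemma}

\begin{proof}
We may assume that $g$ is supported in $[0,\infty)$. The function $G(y)=\int e^{-yx}g(x)\,dx$ is entire, not identically zero, and bounded on $[0,\infty)$. For $x<0$,
\[
\Sigma_\lambda*g(x)=\int e^{\sqrt t\,x}\,\sigma(dt),\qquad\text{where}\quad\sigma(dt)=\frac{G(\sqrt t)}{2\sqrt t}\,\rho(dt).
\]
The first claim follows by dominated convergence.

The zeros of $G$ have no finite accumulation point. If $\sigma$ were zero, $\rho$ would be carried by a locally finite set. Then $S_\lambda$ would be meromorphic in the plane, and so would $\psi$, by \eqref{eq:w} and \eqref{eq:S}. Hence $\sigma\neq0$. Let $t_0$ be the smallest point of its support.

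If $\sigma$ has an atom at $t_0$, then $e^{-\sqrt{t_0}\,x}\,\Sigma_\lambda*g(x)\to\sigma(\{t_0\})\neq0$ as $x\to-\infty$. Otherwise, there is $\delta>0$ such that $\sigma$ has a constant sign on $[t_0,t_0+2\delta]$, and $\sigma([t_0,t_0+\delta])\neq0$. The contribution of $[t_0,t_0+2\delta]$ is then at least a constant times $e^{\sqrt{t_0+\delta}\,x}$ in absolute value, while that of $(t_0+2\delta,\infty)$ is $O(e^{\sqrt{t_0+2\delta}\,x})$. In both cases the second claim follows.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $\psi\in\mathbf B_*$ and $1\leq j\leq N$. There is a smooth well $W$ which is a mirror at $\lambda_j$ and satisfies $\Nc_{\lambda_i}(W)=\{0\}$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Smooth mirrors at $\lambda_j$ exist by Lemma \ref{lem:mirror}. Among them, choose one, $W$, that minimizes $\sum_{i\neq j}\dim\Nc_{\lambda_i}(W)$. Let $g$ and $\tilde u$ be as in \eqref{eq:mirror}, and put $u=\K_{\lambda_j}g$. Then $g=-Wu$, so $\int Wu\tilde u\neq0$. Suppose that for some $i\neq j$ there are non-zero $g_i\in\Nc_{\lambda_i}(W)$ and $\tilde u_i\in\widetilde\Nc_{\lambda_i}(W)$, and put $u_i=\K_{\lambda_i}g_i$.

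Let $Z$ be any smooth well, and let $J$ contain the supports of $W$ and $Z$. For small $\epsilon$, the operator $-(W+\epsilon Z)\K_{\lambda_j}$ on $L^2(J)$ has an algebraically simple real eigenvalue $1/\kappa(\epsilon)$ with $\kappa(0)=1$. This eigenvalue and its left and right eigenvectors depend smoothly on $\epsilon$. The conditions \eqref{eq:mirror} are open, so
\[
W_\epsilon=\kappa(\epsilon)(W+\epsilon Z)
\]
is a smooth mirror at $\lambda_j$ for small $\epsilon\geq0$. Its derivative at $\epsilon=0$ is $\dot W=Z+\kappa'(0)W$.

Let $\lambda$ be any of $\lambda_1,\dots,\lambda_N$. If $f_\epsilon\in\Nc_\lambda(W_\epsilon)$ and $\tilde f\in\widetilde\Nc_\lambda(W)$, pairing the equation for $f_\epsilon$ with $\tilde f$ gives
\begin{equation}\label{eq:pair}
\int(W_\epsilon-W)\,(\K_\lambda f_\epsilon)\,\tilde f=0.
\end{equation}
By compactness of $\K_\lambda$, orthonormal families in $\Nc_\lambda(W_\epsilon)$ converge, along a sequence $\epsilon\downarrow0$, to orthonormal families in $\Nc_\lambda(W)$. Hence $\dim\Nc_\lambda(W_\epsilon)\leq\dim\Nc_\lambda(W)$ for small $\epsilon>0$. Equality holds for $\lambda=\lambda_j$ because $W_\epsilon$ is a mirror, and for the other energies by minimality. Therefore every element of $\Nc_\lambda(W)$ is a limit of elements $f_\epsilon\in\Nc_\lambda(W_\epsilon)$ along such a sequence. Dividing \eqref{eq:pair} by $\epsilon$ and passing to the limit, we get
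\[
\int\dot W u\tilde u=0\qquad\text{and}\qquad\int\dot W u_i\tilde u_i=0.
\]
Eliminating $\kappa'(0)$ gives $\int Zu_i\tilde u_i=C\int Zu\tilde u$, where $C=\int Wu_i\tilde u_i\big/\int Wu\tilde u$ does not depend on $Z$. Since $Z$ is an arbitrary smooth well,
\begin{equation}\label{eq:prod}
u_i\tilde u_i=Cu\tilde u\quad\text{almost everywhere on }\R.
\end{equation}

We now look to the left of the support of $W$, where all four functions are smooth. There $\tilde u=-\Sigma_{\lambda_j}*(W\tilde u)$ and $\tilde u_i=-\Sigma_{\lambda_i}*(W\tilde u_i)$. By Lemma \ref{lem:tail}, neither has a zero near $-\infty$. In the same region,
\[
u(x)=A\sin(\mu_jx+\vartheta)+\Sigma_{\lambda_j}*g(x),\qquad
u_i(x)=A_i\sin(\mu_ix+\vartheta_i)+\Sigma_{\lambda_i}*g_i(x),
\]
and $A\neq0$ by \eqref{eq:mirror}. By Lemma \ref{lem:tail} again, the zeros of $u$ near $-\infty$ form a sequence whose spacing tends to $\pi/\mu_j$. The zeros of $u_i$ near $-\infty$ form a sequence whose spacing tends to $\pi/\mu_i$ if $A_i\neq0$, and there are none if $A_i=0$. In particular $C\neq0$. Then \eqref{eq:prod} forces $u$ and $u_i$ to have the same zeros near $-\infty$, which is impossible because $\mu_i\neq\mu_j$.
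\end{proof}

We return to dimension $d$.

\begin{lemma}\label{lem:glue}
Let $\psi\in\mathbf B$. Let $W_1,\dots,W_N$ be wells such that $W_k$ is a mirror at $\lambda_k$ and $\Nc_{\lambda_j}(W_k)=\{0\}$ for $j\neq k$. There are numbers $\kappa_k>0$ and $r_k$ such that the functions $W_k(\cdot-r_k)$ have disjoint supports in $(0,\infty)$, and such that, for
\begin{equation}\label{eq:V}
V(x)=\sum_{k=1}^N\kappa_kW_k(|x|-r_k),
\end{equation}
the operator $H_V$ has eigenfunctions as described in Theorem \ref{thm:many}.
\end{lemma}

\begin{proof}
In Steps 1 to 3 we fix $j$ and drop it from $\mu$, $c$, $S$ and $\K$. We use the notation $A_\nu$, $y$, $\theta$, $\mathcal V$ of the Appendix, with $\nu=\ell_j+d/2-1$, and we regard $V$ as a function of $r=|x|$.

\emph{Step 1: reduction to the shells.} It is enough to find a non-zero $g\in L^2(0,\infty)$, with compact support in $(0,\infty)$, such that
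\begin{equation}\label{eq:red}
g+V\big(c\,\mathcal V+S(A_\nu)\big)g=0\qquad\text{and}\qquad\int_0^\infty g\,y=0.
\end{equation}
Indeed, identify $g$ and $v=\mathcal Vg$ with functions on $\R^d$ by means of a spherical harmonic of degree $\ell_j$. By Proposition \ref{prop:app}(1) and the second condition in \eqref{eq:red}, $v\in H^2(\R^d)$ and $(-\Delta-\mu^2)v=g$. By Proposition \ref{prop:transfer}(1) and the first condition, $u=cv+S(-\Delta)g$ satisfies $(H_0-\lambda_j)u=g=-Vu$. Finally $u\neq0$ because $g\neq0$.

\emph{Step 2: distant shells.} By Dirichlet's approximation theorem, we can let the integer $n$ tend to infinity along a sequence on which $e^{i\mu_ln}\to1$ for all $l=1,\dots,N$. We take $r_k=kn+a_k$, and we treat $p=(\kappa,a)\in\R^N\times\R^N$ as a parameter ranging over a compact set. Let $J$ be a compact interval containing the supports of all the $W_k$. For large $n$, the intervals $J+r_k$ lie in $(0,\infty)$, are disjoint, and are in increasing order. We look for
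\[
g=\sum_{k}g_k(\cdot-r_k),\qquad\bg=(g_1,\dots,g_N)\in L^2(J)^N.
\]
Then \eqref{eq:red} takes the form $T_n(p)\bg=0$, $L_n(p)\bg=0$, for a bounded operator $T_n(p)$ on $L^2(J)^N$ and a bounded linear form $L_n(p)$.

The $(k,l)$ block of $S(A_\nu)$ is the integral against $\rho(dt)$ of the $(k,l)$ block of $(A_\nu+t)^{-1}$. The latter has norm at most $1/t$, which is $\rho$-integrable. For fixed $t$ it is norm continuous in $a$. By Proposition \ref{prop:app}(2), it converges in norm, uniformly in $a$, to the convolution with $e^{-\sqrt t|x|}/(2\sqrt t)$ if $k=l$, and to $0$ if $k\neq l$. We apply dominated convergence in $t$, and we use Proposition \ref{prop:app}(3) for $\mathcal V$ and $y$. This shows that $T_n$ and $L_n$ are norm continuous in $p$, and converge in norm, uniformly in $p$, to limits $T$ and $L$.

To write these limits, let $\mathcal E$ be the plane spanned by $\cos(\mu\,\cdot)$ and $\sin(\mu\,\cdot)$. For $0\leq k\leq N$ define $h_k\in\mathcal E$ by
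\[
h_k(x)=\frac c\mu\sum_{l>k}\int_J\sin\big(\mu(x-x'-a_l)\big)g_l(x')\,dx'.
\]
Then
\begin{equation}\label{eq:limit}
(T(p)\bg)_k=g_k+\kappa_kW_k\big(\K g_k+h_k(\cdot+a_k)\big),\qquad
L(p)\bg=\frac\mu c\,h_0\Big(\frac{\theta+\pi/2}{\mu}\Big).
\end{equation}

\emph{Step 3: the limit system.} Let $g^\circ$ and $\tilde u$ be the functions attached to the mirror $W_j$, normalized so that $\int g^\circ\tilde u=1$. Let $\mathbf e\in L^2(J)^N$ have $j$-th component $g^\circ$ and all other components zero. Consider the system
\begin{equation}\label{eq:border}
T(p)\bg-\eta\,\mathbf e=0,\qquad\int g_j\tilde u=1,
\end{equation}
with unknown $(\bg,\eta)\in L^2(J)^N\times\R$. The linear operator on the left is block triangular. Its diagonal blocks do not depend on $a$. They are $I+\kappa_kW_k\K$ for $k\neq j$, and
\[
(f,\eta)\mapsto\Big((I+\kappa_jW_j\K)f-\eta g^\circ,\ \int f\tilde u\Big).
\]
All of them are Fredholm of index zero, and they are injective when $\kappa=\mathbf 1=(1,\dots,1)$. For $k\neq j$ this is the hypothesis. For the last block, pairing with $\tilde u$ gives $\eta=0$, then $f\in\R g^\circ$, and then $f=0$. So the operator is invertible for $\kappa$ near $\mathbf 1$ and all $a$.

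Since $(I+\kappa_jW_j\K)g^\circ=(1-\kappa_j)g^\circ$, the solution of \eqref{eq:border} satisfies
\[
g_k=0\ \text{ for }k>j,\qquad g_j=g^\circ,\qquad\eta=1-\kappa_j.
\]
By \eqref{eq:mirror}, $h_{j-1}(x)=R\sin(\mu(x-a_j)+\vartheta)$ with constants $R>0$ and $\vartheta$.

For $k<j$, the $k$-th equation determines $g_k$ linearly in terms of $h_k$, and by \eqref{eq:KK}
\[
h_{k-1}(\cdot+a_k)=h_k(\cdot+a_k)+(\K-\K^*)g_k.
\]
Thus $h_{k-1}=M_kh_k$, where the linear map $M_k:\mathcal E\to\mathcal E$ depends only on $(\kappa_k,a_k)$. This map is invertible. Indeed, if $h_{k-1}=0$, then the $k$-th equation becomes $(I+\kappa_kW_k\K^*)g_k=0$. The operator $I+\kappa_k\K^*W_k$ is invertible, being the adjoint of $I+\kappa_kW_k\K$, and hence so is $I+\kappa_kW_k\K^*$. Therefore $g_k=0$ and $h_k=0$.

By \eqref{eq:limit}, $L(p)\bg$ is obtained by applying to $h_{j-1}$ a non-zero linear form on $\mathcal E$, which depends only on $(\kappa_k,a_k)_{k<j}$. Writing $\eta_j(p)=\eta$ and $\zeta_j(p)=L(p)\bg$, we have shown that
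\begin{equation}\label{eq:F}
\eta_j(p)=1-\kappa_j,\qquad\zeta_j(p)=R_j\sin(\mu_ja_j+\Theta_j),
\end{equation}
where $R_j>0$ and $\Theta_j$ depend only on $(\kappa_k,a_k)_{k<j}$.

\emph{Step 4: a degree argument.} The map $\Phi=(\eta_1,\dots,\eta_N,\zeta_1,\dots,\zeta_N)$ is smooth in $p$. Take $\kappa=\mathbf 1$, and choose $a_1,\dots,a_N$ one after the other so that $\zeta_1,\dots,\zeta_N$ vanish. By \eqref{eq:F}, we obtain a zero $p^*$ of $\Phi$ at which the Jacobian matrix is triangular with non-zero diagonal entries. Hence $\Phi$ has Brouwer degree $\pm1$ at $0$ on a small closed ball $\mathcal B$ centred at $p^*$, on which all the $\kappa_k$ are positive.

By Step 2, for large $n$ and $p\in\mathcal B$, the $N$ systems \eqref{eq:border} remain uniquely solvable when $T$ is replaced by $T_n$. Using these solutions and the forms $L_n$, we define a continuous map $\Phi_n$ in the same way as $\Phi$. It converges to $\Phi$ uniformly on $\mathcal B$. So for large $n$ it has a zero in $\mathcal B$. At this zero, for every $j$, the solution $\bg$ is non-zero and satisfies $T_n\bg=0$ and $L_n\bg=0$. This is \eqref{eq:red}.
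\end{proof}

\subsubsection*{End of the proof of Theorem \ref{thm:many}}
Apply Lemma \ref{lem:glue} to the smooth wells given by Lemma \ref{lem:generic}. The potential \eqref{eq:V} is radial, non-positive and compactly supported. It is smooth because it vanishes near the origin. \qed

\subsection{Number of embedded eigenvalues}
For short range potentials, the discreteness of the point spectrum in $(0,\infty)$ is part of the theory developed in \cite{BN,ZHZ}. For compactly supported ones, the transfer relation gives a short proof which also excludes accumulation at $0$.

\begin{theorem}\label{thm:finite}
Let $\psi\in\mathbf B$, and let $V$ be bounded and real with compact support. For every $E>0$, the operator $H_V$ has finitely many eigenvalues in $(0,E]$, counted with multiplicity. If moreover $V\in C^1_c(\R^d)$ and $z\psi'(z)\to\infty$ as $z\to\infty$, then it has finitely many eigenvalues in $(0,\infty)$.
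\end{theorem}

Together with Theorem \ref{thm:many}, this gives the following characterization. It applies to all the functions in \eqref{eq:examples}.

\begin{corollary}\label{cor:iff}
Let $d\geq1$, and let $\psi\in\mathbf B_*$ satisfy $z\psi'(z)\to\infty$. A subset of $(0,\infty)$ is contained in the point spectrum of $\psi(-\Delta)+V$ for some real $V\in C_c^\infty(\R^d)$ if and only if it is finite.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that $(u_n)$ is an infinite orthonormal sequence of eigenfunctions with eigenvalues $\lambda_n\in(0,E]$. Then $(H_0+1)u_n$ tends weakly to $0$. Since $V(H_0+1)^{-1}$ is compact, $g_n=-Vu_n$ tends to $0$ in $L^2$. By Proposition \ref{prop:transfer}, $v_n=\Lambda_{\lambda_n}u_n$ satisfies $(-\Delta-q_n)v_n=g_n$, belongs to $H^2$, and is supported in a fixed ball.

Put $f_n=e^{x_1}v_n$, so that $e^{x_1}g_n=(-\Delta-1-q_n+2\partial_1)f_n$. By Plancherel's theorem and Poincar\'e's inequality,
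\[
\|e^{x_1}g_n\|\geq2\|\partial_1f_n\|\geq C^{-1}\|f_n\|,
\]
with $C$ independent of $n$. Hence $v_n\to0$ in $L^2$. As the $q_n$ are bounded, the equation shows that $v_n\to0$ in $H^2$. By \eqref{eq:w} and \eqref{eq:S},
\[
1/w_{\lambda_n}(z)\leq1/w_E(z)\leq C'(1+z).
\]
It follows that $u_n\to0$ in $L^2$, a contradiction.

For the second claim we use the virial argument of \cite{Weidmann}. Let $H_Vu=\lambda u$ with $\|u\|=1$. For $\tau>1$, write $f_\tau=f(\tau\,\cdot)$. Then $\psi(-\tau^{-2}\Delta)u_\tau=(\lambda-V_\tau)u_\tau$, so
\[
\big\langle u_\tau,\big(\psi(-\Delta)-\psi(-\tau^{-2}\Delta)\big)u\big\rangle=\langle u_\tau,(V_\tau-V)u\rangle.
\]
By concavity, $0\leq\psi(z)-\psi(\tau^{-2}z)\leq(1-\tau^{-2})\psi(z)$. We may therefore divide by $\tau-1$ and let $\tau\downarrow1$. With the unitary Fourier transform, this gives
\[
2\int|\xi|^2\psi'(|\xi|^2)\,|\hat u(\xi)|^2\,d\xi=\int(x\cdot\nabla V)\,u^2\leq\|x\cdot\nabla V\|_\infty.
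\]
On the other hand, $\|(H_0-\lambda)u\|\leq\|V\|_\infty$. By Chebyshev's inequality, $|\hat u|^2$ gives mass at least $3/4$ to the set where $\psi(|\xi|^2)\geq\lambda-2\|V\|_\infty$. Since $z\psi'(z)\to\infty$, the eigenvalues $\lambda$ are bounded above, and the first claim applies.
\end{proof}

\section{Point spectrum of step potentials}

All the potentials constructed above surround a cavity. For step potentials, the transfer relation shows that this is unavoidable, whatever the height of the step.

\begin{theorem}\label{thm:step}
Let $\psi\in\mathbf B$, and let $F\subset\R^d$ be a compact set whose complement has no bounded component.
\begin{enumerate}
\item For every $\kappa\in\R$, the operator $H_0+\kappa\Ind_F$ has no positive eigenvalue.
\item If $\lambda>0$, and $u\in L^2(\R^d)$ vanishes on $F$ and is $\lambda$-invariant for $H_0$ outside $F$, then $u=0$.
\end{enumerate}
\end{theorem}

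Part (2) is the case $\kappa=+\infty$, which corresponds to killing the process at its first entrance into $F$.

\begin{proof}
In both cases we are given $\lambda>0$ and a function $u$ which is $\lambda$-invariant outside $F$. By Proposition \ref{prop:transfer}(2), $v=\Lambda_\lambda u$ vanishes outside $F$. In case (2), this gives
\[
0=\langle u,v\rangle=\int w_\lambda(|\xi|^2)\,|\hat u(\xi)|^2\,d\xi,
\]
so $u=0$.

In case (1), $v\in H^2$, and $(H_0+\kappa-\lambda)u=\kappa(1-\Ind_F)u$ vanishes on $F$. Let $P(z)=z-\psi^{-1}(\lambda-\kappa)$ if $\kappa\leq\lambda$, and $P(z)=1$ otherwise. As $P(-\Delta)$ is a differential operator, $P(-\Delta)v$ vanishes outside $F$. Therefore
\[
0=\big\langle(H_0+\kappa-\lambda)u,P(-\Delta)v\big\rangle
=\int\big(\psi(|\xi|^2)+\kappa-\lambda\big)P(|\xi|^2)\,w_\lambda(|\xi|^2)\,|\hat u(\xi)|^2\,d\xi.
\]
The factor in front of $|\hat u|^2$ is positive almost everywhere, so $u=0$.
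\end{proof}

\subsection{Example}
The condition on $F$ cannot be dropped in Theorem \ref{thm:step}(1). Let $\psi\in\mathbf B$ and $\lambda>0$. By Lemma \ref{lem:mirror}, for small $\epsilon$ a positive multiple of $-\Ind_{[0,\epsilon]}$ is a mirror at $\lambda$. Lemma \ref{lem:glue} with $N=1$ then gives $\kappa<0$ and $r>0$ such that $\lambda$ is an eigenvalue of
\[
H_0+\kappa\,\Ind_{\{r\leq|x|\leq r+\epsilon\}}.
\]
On the line, this means that a single square well never has a positive eigenvalue, while a double square well can have one.

\subsubsection{Example: the Cauchy process on the line}
Take $d=1$, $\psi(z)=\sqrt z$ and $\lambda=1$. Then $q=1$, $c=2$ and $w_1(z)=S_1(z)=(1+\sqrt z)^{-1}$, so that
\[
\Sigma_1(x)=\frac1\pi\int_0^\infty\frac{ye^{-y|x|}}{1+y^2}\,dy.
\]
For $\Omega=(-\pi/2,\pi/2)$ we have $\varphi=\cos$ on $\Omega$ and $\gamma=\delta_{-\pi/2}+\delta_{\pi/2}$. The eigenfunction \eqref{eq:u} is a mollification of
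\[
2\cos(x)\,\Ind_{\{|x|<\pi/2\}}-\Sigma_1(x-\pi/2)-\Sigma_1(x+\pi/2).
\]
This function tends to $-\infty$ at $\pm\pi/2$ and behaves like $-2/(\pi x^2)$ at infinity. Up to a constant, it is the surface value of the two-source velocity potential of \cite{McIver}.

\section{Conclusions}

We have shown that Kato's theorem has no analogue for $\psi(-\Delta)+V$ when $\psi\in\mathbf B$. No assumption of decay or smoothness on $V$ excludes positive eigenvalues, and neither does the assumption $V\leq0$. For the fractional and relativistic operators, the potentials in $C_c^\infty$ can embed every finite set of energies and no infinite one. The hypothesis that there are no embedded eigenvalues, which is made in the scattering and dispersive theory of these operators, is therefore not automatic. Theorem \ref{thm:step} provides a class of large potentials for which it holds.

Both the positive and the negative results come from the relation \eqref{eq:transfer}. In one direction, the kernel $\Lambda_\lambda$ sends an eigenfunction to a compactly supported function, to which local arguments apply. In the other direction, its inverse attaches a non-vanishing tail to a Brownian ground state.

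Some questions are left open. We prescribe a subset of the positive point spectrum, and we do not prove that the potential can be chosen with no other positive eigenvalue. We also do not know whether non-negative potentials, or radially monotone ones, can have embedded eigenvalues.

\appendix
\section{The classical radial Laplacian}

Let $Y$ be a normalized spherical harmonic of degree $\ell$, and put $\nu=\ell+d/2-1\geq-1/2$. For $d=1$, the degrees $0$ and $1$ stand for even and odd functions. The map $f\mapsto|x|^{-(d-1)/2}f(|x|)Y(x/|x|)$ identifies $L^2(0,\infty)$ with a reducing subspace of $-\Delta$. On it, $-\Delta$ acts as a non-negative self-adjoint realization $A_\nu$ of $-\partial_r^2+(\nu^2-\frac14)r^{-2}$. For $t>0$, the resolvent $(A_\nu+t)^{-1}$ has the kernel
\[
R_t(r,r')=\sqrt{rr'}\,I_\nu\big(\sqrt t\min(r,r')\big)K_\nu\big(\sqrt t\max(r,r')\big),
\]
where $I_\nu$ and $K_\nu$ are the modified Bessel functions. For $\mu>0$, let
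\[
y(r)=\sqrt{\pi\mu r/2}\,J_\nu(\mu r),\qquad y^*(r)=\sqrt{\pi\mu r/2}\,Y_\nu(\mu r),\qquad\theta=\frac{\pi\nu}2+\frac\pi4,
\]
where $J_\nu$ and $Y_\nu$ are the Bessel functions. For $g\in L^2(0,\infty)$ with compact support in $(0,\infty)$, we set
\[
\mathcal Vg(r)=\frac1\mu\int_r^\infty\big(y^*(r)y(r')-y(r)y^*(r')\big)g(r')\,dr'.
\]

\begin{proposition}\label{prop:app}
\begin{enumerate}
\item If $\int gy=0$, then $\mathcal Vg$ corresponds to a compactly supported function $v\in H^2(\R^d)$ such that $(-\Delta-\mu^2)v$ corresponds to $g$.
\item For fixed $t>0$, $R_t(r,r')=(1+o(1))\,e^{-\sqrt t|r-r'|}/(2\sqrt t)$ as $\min(r,r')\to\infty$.
\item As $\min(r,r')\to\infty$, $y(r)=\cos(\mu r-\theta)+o(1)$ and
\[
y^*(r)y(r')-y(r)y^*(r')=\sin\big(\mu(r-r')\big)+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $y$ and $y^*$ solve the homogeneous radial equation at energy $\mu^2$, and their Wronskian is $\mu$. So $\mathcal Vg$ is the solution of the inhomogeneous equation that vanishes for large $r$. If $\int gy=0$, it is a multiple of $y$ near $0$, and $y$ corresponds to a smooth solution of the Helmholtz equation on $\R^d$. This proves (1). Parts (2) and (3) follow from the classical asymptotics \cite[Chapter VII]{Watson}
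\[
I_\nu(x)\sim\frac{e^x}{\sqrt{2\pi x}},\qquad K_\nu(x)\sim\sqrt{\frac\pi{2x}}\,e^{-x},\qquad
\sqrt{\frac{\pi x}2}\,\big(J_\nu(x)+iY_\nu(x)\big)=e^{i(x-\theta)}+o(1).\qedhere
\]
\end{proof}

\end{document}
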